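# Reflection groups of the selfdual Eisenstein and Hurwitz lattices in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that for every $n\ge2$ the automorphism group of the selfdual Lorentzian lattice $I_{n,1}$ over the Eisenstein or Hurwitz integers is generated by reflections. Thus the Eisenstein–Picard modular groups and their quaternionic analogues are finite-covolume reflection groups on $\mathbb CH^n$ and $\mathbb HH^n$, however large $n$ is. Each is generated by the conjugates of one reflection of order 6, and the quotient spaces are simply connected. Covering radii enter only for $n\le3$. In higher dimensions they are replaced by an induction that carries chains of mirrors from a lattice to its Kneser neighbors.

## 1. Introduction

Real hyperbolic reflection groups are a low-dimensional phenomenon. The reflections of the $\mathbb Z$-lattice $I_{n,1}$ generate a finite-index subgroup of its automorphism group only for $n\le19$. By theorems of Vinberg [19] and Prokhorov [17], real hyperbolic space of large dimension carries no discrete reflection group of finite covolume at all.

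Allcock [1] began the corresponding study of the selfdual Lorentzian lattices over the Eisenstein, Gaussian and Hurwitz integers $\mathcal E$, $\mathcal G$ and $\mathcal H$. Call a lattice $L$ reflective if the group $\operatorname{Reflec}L$ generated by its reflections has finite index in $\operatorname{Aut}L$. He proved that $I^{\mathcal E}_{n,1}$ is reflective for $n=1,2,3,4,7$ and that $I^{\mathcal H}_{n,1}$ is reflective for $n=1,2,3,5$.

In this paper we show that both lists continue forever, without gaps. Write $\operatorname{Reflec}_0L$ for the group generated by the reflections in vectors of norm 1. Our main result (Thm. 7.2) is that
$$
\begin{aligned}
\operatorname{Aut}I^{\mathcal E}_{n,1}&=\operatorname{Reflec}I^{\mathcal E}_{n,1}=\operatorname{Reflec}_0I^{\mathcal E}_{n,1}\times\{\pm I\},\\
\operatorname{Aut}I^{\mathcal H}_{n,1}&=\operatorname{Reflec}I^{\mathcal H}_{n,1}=\operatorname{Reflec}_0I^{\mathcal H}_{n,1}
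\end{aligned}
\qquad\text{for all } n\ge2 .
$$
In particular, the theorem of Vinberg and Prokhorov has no complex or quaternionic analogue, even for arithmetic groups. The theorem also identifies the groups $\operatorname{Reflec}_0I^{\mathcal E}_{7,1}$ and $\operatorname{Reflec}_0I^{\mathcal H}_{5,1}$, which were asked about in [1, §6]. We do not treat the Gaussian lattices.

The constructions of Deligne and Mostow [8], Mostow [16] and Thurston [18] give reflection groups on $\mathbb CH^n$ for $n\le9$. The largest examples in print act on $\mathbb CH^{13}$ and $\mathbb HH^7$, and come from the Leech lattice [2]; see [5] for a recent account. Belolipetsky's survey [6] records that it was unclear whether to expect a bound on the dimension in the complex case. For the lattices considered here, the case $n=2$ has been studied by Falbel and Parker [10] and by Mark, Paupert and Polletta [15], who show that both groups are generated by reflections. Xie, Wang and Jiang [20] give generators for $n=3$ over $\mathcal E$. Recently Engel [9] obtained the case of $I^{\mathcal E}_{12,1}$ from a period map for Calabi–Yau threefolds.

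The method of [1] and [2] is to write $L$ as the sum of a positive-definite lattice $\Lambda$ and a hyperbolic plane, and to use reflections to reduce the height of a null vector. This needs $\Lambda$ to have small covering radius, which fails in high dimensions. We use it only to start an induction.

Call two vectors of norm 1 adjacent if their mirrors meet in hyperbolic space or on its boundary. Adjacent vectors are equivalent under reflections, and the orthogonal complement of a norm 1 vector in $I_{n,1}$ is $I_{n-1,1}$. So everything comes down to showing that the adjacency graph is connected. We prove more: the graph is connected for every sublattice $M$ defined by one linear congruence modulo the ramified prime $\pi$. There are two steps.

First, this stronger statement in dimension $n-1$ lets us push a path in the graph of $L$ into the graph of $M$. Second, two nonadjacent vectors $r,s$ of norm 1 are both orthogonal to a third such vector $t$, provided we allow $t$ to have a power of $\pi$ as denominator. There is a chain of neighbors, in the sense of Kneser [14], from $L$ to a selfdual lattice containing $t$, and every member of the chain contains $r$ and $s$. In the last lattice we have the path $r,t,s$. The first step pulls this path back along the chain, one neighbor at a time, until it lies in $L$.

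Sections 2 and 3 contain background on lattices and null vectors. Section 4 treats the low dimensions. The two steps just described occupy Sections 5 and 6, and Section 7 draws the conclusions about groups. In Section 8 we point out what goes wrong over $\mathbb Z$ and $\mathcal G$. Heights, translations, and the uses of the braid relation and the spinor norm in Section 7 are all taken from [1].

## 2. Lattices

Throughout, $\mathcal R$ is either $\mathcal E=\mathbb Z[\omega]$, where $\omega=(-1+\sqrt{-3})/2$, or the Hurwitz ring $\mathcal H$. We write $\mathbb K$ for $\mathbb C$ or $\mathbb H$ accordingly, and set
$$
(\pi,\eta,p)=(\sqrt{-3},\ \omega,\ 3)\ \text{ if }\mathcal R=\mathcal E,\qquad
(\pi,\eta,p)=(1+\mathrm i,\ \mathrm i,\ 2)\ \text{ if }\mathcal R=\mathcal H .
$$
Thus $p=|\pi|^2$. We will use the following elementary facts without further comment.

- We have $\pi\mathcal R=\mathcal R\pi=\bar\pi\mathcal R$, and $\mathbb F=\mathcal R/\pi\mathcal R$ is a field with 3 or 4 elements. Each nonzero class contains a unit, and the units span $\mathcal R$ additively.
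- The map $x\mapsto2\operatorname{Re}x$ carries $\mathcal R$ onto $\mathbb Z$ and $\pi\mathcal R$ onto $p\mathbb Z$. The unit $\eta$ satisfies $\eta-1\in\pi\mathcal R$ and $2\operatorname{Re}(\eta-1)=-p$.
- The group $\operatorname{Im}\mathcal R$ of imaginary elements is spanned by $\sqrt{-3}$, respectively by $\mathrm i,\mathrm j,\mathrm k$. Its covering radius is $\sqrt3/2$. The covering radius of $\mathcal R$ is $1/\sqrt3$, respectively $1/\sqrt2$.
- The units $\xi$ of order 6 are those with real part $1/2$. They satisfy $1-\xi=\bar\xi$ and $\bar\xi^2=-\xi$. They generate the unit group, and their differences span $\operatorname{Im}\mathcal R$.

Our conventions are those of [1]. A lattice is a free right $\mathcal R$-module of finite rank with an $\mathcal R$-valued Hermitian form $\langle x|y\rangle$, linear in $y$. The norm of $x$ is $x^2=\langle x|x\rangle$. A lattice is selfdual if every linear map from it to $\mathcal R$ is the inner product with a unique lattice vector. A selfdual sublattice of a selfdual lattice is an orthogonal summand, and its complement is selfdual. The lattice $I_{n,1}$ is $\mathcal R^{n+1}$ with the form $\operatorname{diag}[1,\dots,1,-1]$. Its negative lines form the hyperbolic space $\mathbb KH^n$.

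The $\xi$-reflection in a vector $r$ of positive norm is
$$
x\mapsto x-r(1-\xi)\langle r|x\rangle/r^2 .
$$
It fixes the mirror $r^\perp$ pointwise and sends $r$ to $r\xi$. It preserves the lattice if $r^2=1$ and $\xi$ is any unit, and also if $r^2=2$ and $\xi=-1$. In this paper *root* always means a lattice vector of norm 1; these are the short roots of [1].

We need two classification results [1, Thms. 7.1 and 7.2]. For the second, see also [11] and [4].

**Theorem 2.1.** *A selfdual lattice of signature $(n,1)$ is isometric to $I_{n,1}$. A positive-definite selfdual lattice of dimension $m\le3$ is isometric to $\mathcal R^m$.* $\square$

We say that a sublattice $M$ is *large* in $L$ if it is the kernel of an $\mathcal R$-linear map $f:L\to\mathbb F$. We allow $f=0$, so that $L$ is large in itself. If $J$ is any sublattice of $L$ then $J\cap M$ is large in $J$.

**Lemma 2.2.** *If $\Lambda$ is selfdual of dimension at least 4, then the norms of the vectors in any large sublattice of $\Lambda$ take every value modulo $p$.*

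*Proof:* The space $\Lambda/\Lambda\pi$ carries a nondegenerate form, which is symmetric over $\mathbb F_3$ or Hermitian over $\mathbb F_4$. A hyperplane in it has dimension at least 3, and its radical has dimension at most 1. So it contains a nondegenerate plane. Such a plane represents every element of $\mathbb F_p$. $\square$

We call roots $r$ and $s$ *adjacent* if $|\langle r|s\rangle|\le1$. This means that their mirrors coincide, meet orthogonally, or meet at a boundary point. For a lattice $M$, we write $X(M)$ for the graph of its roots under adjacency. The statement we will prove by induction is:

> $P(n)$: for every large sublattice $M$ of $I_{n,1}$, the graph $X(M)$ is nonempty and connected.

## 3. Null vectors

Let $L$ be selfdual of signature $(n,1)$ with $n\ge1$, and let $\rho$ be a primitive null vector. The *height* of a vector $x$ is $\langle\rho|x\rangle$. By selfduality there is a vector of height 1. After adding a multiple of $\rho$ to it we obtain a null vector $\sigma$ of height 1. Then $L$ is the orthogonal sum of the span of $\sigma$ and $\rho$ and a positive-definite selfdual lattice $\Lambda$ of dimension $n-1$.

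We write $(\lambda;\mu,\nu)$ for $\lambda+\sigma\mu+\rho\nu$, so that
$$
\langle(\lambda;\mu,\nu)|(\lambda';\mu',\nu')\rangle=\langle\lambda|\lambda'\rangle+\bar\mu\nu'+\bar\nu\mu' .
$$
For each $\lambda\in\Lambda$ there are null vectors $(\lambda;1,\nu)$ and roots $(\lambda;1,\nu)$ in $L$. In each case $\nu$ is determined up to addition of an element of $\operatorname{Im}\mathcal R$. In particular, $L$ is spanned by its null vectors.

For $x\in\Lambda\otimes\mathbb R$ and imaginary $z\in\mathbb K$, the translation $T_{x,z}$ is the isometry
$$
(\lambda;\mu,\nu)\mapsto\bigl(\lambda+x\mu;\ \mu,\ \nu-\langle x|\lambda\rangle+(z-x^2/2)\mu\bigr).
$$
It preserves $L$ exactly when $x\in\Lambda$ and $z-x^2/2\in\mathcal R$. The translations preserving $L$ act transitively on the null vectors of height 1. For $S\in\operatorname{Aut}\Lambda$ we have
$$
T_{x,z}T_{x',z'}=T_{x+x',\,z+z'+\operatorname{Im}\langle x'|x\rangle},\qquad ST_{x,z}S^{-1}=T_{Sx,z}. \tag{3.1}
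$$

The next lemma is a form of the height reduction of [1, §5]. It is our only use of covering radii.

**Lemma 3.1.** *Suppose $n=2$, or that $n=3$ and $\mathcal R=\mathcal E$. Then any two primitive null vectors of $I_{n,1}$ are joined by a finite sequence of null vectors in which consecutive terms have unit inner product.*

*Proof:* Call the vectors $\rho$ and $v$, and let $\mu=\langle\rho|v\rangle$. We use induction on $|\mu|^2$. If $\mu=0$ then $v$ is a unit multiple of $\rho$, and $\rho,\sigma,v$ is the required sequence.

Otherwise $v=(x;1,z)\mu$ with $x\in\Lambda\otimes\mathbb R$ and $2\operatorname{Re}z=-x^2$. By Thm. 2.1, $\Lambda$ is $\mathcal E$, $\mathcal E^2$ or $\mathcal H$, so there is $\lambda\in\Lambda$ with $(x-\lambda)^2\le2/3$. For a null vector $\rho'=(\lambda;1,\nu)$ of $L$ we have
$$
\langle\rho'|v\rangle\mu^{-1}=\langle\lambda|x\rangle+z+\bar\nu .
$$
The real part of this is $-(x-\lambda)^2/2$. We may choose $\nu$ so that the imaginary part has absolute value at most $\sqrt3/2$. Then
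$$
|\langle\rho'|v\rangle|^2\le\left(\tfrac19+\tfrac34\right)|\mu|^2<|\mu|^2 .
$$
Since $\langle\rho|\rho'\rangle=1$, the lemma follows by applying the inductive hypothesis to $\rho'$ and $v$. $\square$

## 4. Low dimensions

We begin with the base of the induction.

**Lemma 4.1.** *$P(2)$ holds.*

*Proof:* Let $L=I_{2,1}$ and $M=\ker f$. For a primitive null vector $\rho$ of $L$, let $S(\rho)$ be the set of roots $r\in M$ with $|\langle\rho|r\rangle|\le1$. The complement of any root is a copy of $I_{1,1}$, so every root of $M$ lies in some $S(\rho)$. By Lemma 3.1 it suffices to prove two things:

(i) if $\rho$ and $\sigma$ are null and $\langle\rho|\sigma\rangle=1$, then $S(\rho)$ meets $S(\sigma)$;

(ii) each $S(\rho)$ lies in one component of $X(M)$.

We use the coordinates of Section 3. Here $\Lambda$ is spanned by a root $e$, and we identify it with $\mathcal R$.

(i) If $f(\rho)=f(\sigma)=0$ then the root $\sigma+\rho\xi$, where $\xi$ is a unit of order 6, lies in both sets. Otherwise we may suppose by symmetry that $f(\rho)\ne0$. Then $e+\rho a\in M$ for some $a$ that is zero or a unit, and this root lies in both sets.

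(ii) A root is adjacent to its unit multiples. So we need only consider the roots $e+\rho a$ of height 0 and the roots $(x;1,\nu)$ of height 1.

Suppose first that $M$ contains a root of height 0. Such roots are mutually adjacent, and the set of $a$ for which $e+\rho a\in M$ contains a coset of $\pi\mathcal R$. We have
$$
\langle e+\rho a|(x;1,\nu)\rangle=x+\bar a,
$$
and by choosing $a$ in this coset we can make the right side zero or a unit. So every root of height 1 is adjacent to a root of $M$ of height 0, which proves (ii) in this case.

Now suppose that $M$ has no root of height 0. Then $f(\rho)=0$ and $f(e)\ne0$. A root $(x;1,\nu)$ lies in $M$ exactly when $x$ lies in a certain coset of $\pi\mathcal R$; we say that this root lies over $x$. Take $x$ and $x'$ in this coset with $|x-x'|^2=p$, and take a root $t'$ over $x'$. For a root $t$ over $x$ we have
$$
\operatorname{Re}\langle t|t'\rangle=1-\tfrac12|x-x'|^2=1-\tfrac p2 .
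$$
As $t$ varies over $x$, the inner product $\langle t|t'\rangle$ takes every value in $\mathcal R$ with this real part.

If $\mathcal R=\mathcal E$, choose $t$ with $\langle t|t'\rangle=\bar\omega$. Then $\langle t|t'+\rho\sqrt{-3}\rangle=\omega$, so $t$ is adjacent to both $t'$ and $t'+\rho\sqrt{-3}$. If $\mathcal R=\mathcal H$, choose $t$ orthogonal to $t'$. Then $t$ is adjacent to $t'$, $t'+\rho\mathrm i$, $t'+\rho\mathrm j$ and $t'+\rho\mathrm k$.

Since $t'$ was arbitrary, in either case all the roots over $x'$ lie in one component, and this component contains a root over $x$. Finally, $\pi\mathcal R$ is spanned additively by its elements of absolute value $\sqrt p$. So all the height 1 roots of $M$ lie in one component. $\square$

One further case is too small for the representation theorem used in Section 6, so we treat it here.

**Lemma 4.2.** *The graph $X(I^{\mathcal E}_{3,1})$ is connected.*

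*Proof:* Every root is orthogonal to some primitive null vector $\rho$. The form on $\rho^\perp$ is positive semidefinite, so the roots in $\rho^\perp$ are mutually adjacent. If two null vectors have unit inner product then the complement of their span is $\mathcal E^2$, so some root is orthogonal to both. Now apply Lemma 3.1. $\square$

## 5. Passing to a sublattice

This section contains the first step of the induction. The idea is to replace each root along a path in $L$ by the roots of $M$ orthogonal to it.

**Lemma 5.1.** *Suppose $n\ge3$ and that $P(n-1)$ holds. Let $L$ be selfdual of signature $(n,1)$ and let $M$ be large in $L$. Then $M$ contains a root, and any two roots of $M$ that are joined by a path in $X(L)$ are joined by a path in $X(M)$.*

*Proof:* Write $M=\ker f$. If $r$ is any root of $L$ then $r^\perp\cong I_{n-1,1}$, and $r^\perp\cap M$ is large in $r^\perp$. By $P(n-1)$ there are roots in $r^\perp\cap M$, and they all lie in one component of $X(M)$. Call this component $c(r)$. If $r\in M$ then $r$ is adjacent to these roots, so $c(r)$ is the component containing $r$. It therefore suffices to prove that $c(r)=c(s)$ whenever $r$ and $s$ are adjacent roots of $L$.

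*Orthogonal roots.* Suppose $\langle r|s\rangle=0$, and let $K\cong I_{n-2,1}$ be the complement of their span. If $f$ vanishes on $K$ then any root of $K$ lies in both $c(r)$ and $c(s)$.

Otherwise, since $K$ is spanned by null vectors, there is a null vector $v\in K$ with $f(v)\ne0$. Choose $a,b\in\mathcal R$ such that $r+va$ and $s+vb$ lie in $M$. The first of these roots is orthogonal to $s$ and the second to $r$, so they lie in $c(s)$ and $c(r)$ respectively. They are also orthogonal to each other. Hence $c(r)=c(s)$.

*Roots with unit inner product.* Multiplying $s$ by a unit does not change $c(s)$, so suppose $\langle r|s\rangle=1$. Then $s-r$ is null and orthogonal to $r$. So $s=r+\rho a$ for some primitive null vector $\rho\in r^\perp$ and some $a\in\mathcal R$. Writing $a$ as a sum of units, and proceeding one unit at a time, we reduce to the case
$$
s=r+\rho .
$$

Choose a null vector $\sigma\in r^\perp$ of height 1, and let $\Lambda$ be the complement of the span of $r$, $\sigma$ and $\rho$. It is positive-definite and selfdual, of dimension $n-2\geq 1$. If $n\le5$ then $\Lambda$ contains a root $e$, by Thm. 2.1. This root is orthogonal to $r$ and $s$, so $c(r)=c(e)=c(s)$ by the previous case.

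From now on we suppose $n\ge6$. Now $\Lambda$ may have no roots, but Lemma 2.2 applies to it. There are two possibilities.

(a) *Suppose $f(\rho)=0$.* Choose $\lambda\in\Lambda\cap M$ with $\lambda^2\equiv1\pmod p$. Then choose $\nu,\beta\in\mathcal R$ with $2\operatorname{Re}(\bar\pi\nu)=1-\lambda^2$ and $\bar\pi\beta=\eta-1$. Define
$$
t=\lambda+\sigma\pi+\rho\nu,\qquad t'=t-r\pi+\rho\beta .
$$
Both vectors lie in $M$, because $\lambda$, $\rho$ and $L\pi$ do. Clearly $t$ is a root of height $\pi$ orthogonal to $r$. Furthermore,
$$
\begin{aligned}
t'^2&=1+p+2\operatorname{Re}(\bar\pi\beta)=1,\\
\langle s|t'\rangle&=-\pi+\pi=0,\\
\langle t|t'\rangle&=1+\bar\pi\beta=\eta .
\end{aligned}
$$
So $t\in c(r)$ and $t'\in c(s)$, and these two roots are adjacent. Hence $c(r)=c(s)$.

(b) *Suppose $f(\rho)\ne0$.* Then $M$ contains roots of the form $r+\rho a$. They are mutually adjacent, so they lie in one component $C$. We will show that $c(r)=C$. The same argument, applied to $s$, gives $c(s)=C$.

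If $r\in M$ there is nothing to prove. Otherwise $r+\rho a\in M$ for some unit $a$. By adding a multiple of $\rho$ to $\sigma$ we obtain a vector $w\in r^\perp\cap M$ of height 1. The span of $r$, $w$ and $\rho$ is selfdual, so its complement is selfdual of dimension $n-2\ge4$. By Lemma 2.2 this complement contains a vector $\lambda\in M$ with $\lambda^2\equiv1-w^2\pmod p$. Choose $\beta\in\pi\mathcal R$ with $2\operatorname{Re}\beta=1-w^2-\lambda^2$. Then
$$
t=\lambda+w+\rho\beta
$$
is a root of $r^\perp\cap M$, so it lies in $c(r)$. Since $\langle r+\rho a|t\rangle=\bar a$ is a unit, $t$ also lies in $C$. $\square$

*Remark:* The proof uses nothing about $\Lambda$ beyond its reduction modulo $\pi$, once $n\ge6$. This is why the argument is insensitive to the vast number of selfdual lattices in high dimensions, and to their large covering radii.

## 6. Neighbors

For the second step we need Tartakowsky's theorem, which is the rank one case of the main theorem of [12]:

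*A positive-definite integral quadratic form in at least five variables represents every sufficiently large integer that it represents over $\mathbb Z_\ell$ for all primes $\ell$.*

**Lemma 6.1.** *Suppose $n\ge4$, or that $n=3$ and $\mathcal R=\mathcal H$. If $r$ and $s$ are nonadjacent roots of $I_{n,1}$, then some lattice vector orthogonal to both has norm a power of $p$.*

*Proof:* Since $|\langle r|s\rangle|>1$, the span of $r$ and $s$ has signature $(1,1)$. Its complement $N$ is therefore positive-definite, of dimension $n-1$. Let $d=2$ or $4$ be the rank of $\mathcal R$ over $\mathbb Z$. We regard $x\mapsto x^2$ as a quadratic form on $N$ in $d(n-1)\ge6$ variables, with bilinear form $2\operatorname{Re}\langle x|y\rangle$. It suffices to show that for all large $k$ it represents $p^{2k}$ over every $\mathbb Z_\ell$.

A nondegenerate quadratic form over $\mathbb Q_p$ in at least five variables represents 1. Clearing denominators, we see that $N\otimes\mathbb Z_p$ represents $p^{2k}$ for all large $k$.

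Now let $\ell\ne p$. The bilinear form on $r^\perp\cong I_{n-1,1}$ has determinant a power of $p$, so it is nondegenerate modulo $\ell$. As a $\mathbb Z$-module, $N$ is a direct summand of $r^\perp$ of corank $d$. Hence the radical of $N/\ell N$ has dimension at most $d$, and $N/\ell N$ contains a nondegenerate subspace of dimension at least $d(n-2)\ge4$. This subspace represents every nonzero element of $\mathbb F_\ell$. By Hensel's lemma, $N\otimes\mathbb Z_\ell$ represents every $\ell$-adic unit, and in particular $p^{2k}$. $\square$

The next lemma is Kneser's neighbor construction [14]. Its quaternionic form is studied in [4].

**Lemma 6.2.** *Let $L$ be selfdual, and suppose $y\in L$ has norm divisible by $p$ and does not lie in $L\pi$. Define*
$$
M=\{x\in L:\langle y|x\rangle\in\pi\mathcal R\},\qquad L'=M+y\pi^{-1}\mathcal R .
$$
*Then $L'$ is a selfdual lattice, and $M$ is large in both $L$ and $L'$.*

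*Proof:* Since $L$ is selfdual and $y\notin L\pi$, the map $x\mapsto\langle y|x\rangle$ induces an isomorphism $L/M\cong\mathbb F$. The vector $z=y\pi^{-1}$ has integral norm and integral inner products with $M$, so the form is $\mathcal R$-valued on $L'$. We have $z\notin M$ and $z\pi=y\in M$, so $L'/M\cong\mathbb F$. Thus $L'$ is an integral lattice with the same covolume as the selfdual lattice $L$, and so it is selfdual. $\square$

We can now complete the induction.

**Theorem 6.3.** *$P(n)$ holds for all $n\ge2$. In particular, $X(I_{n,1})$ is connected.*

*Proof:* The case $n=2$ is Lemma 4.1. Suppose $n\ge3$ and that $P(n-1)$ holds. Then Lemma 5.1 applies to every selfdual lattice of signature $(n,1)$. By that lemma, $P(n)$ will follow once we show that $X(I_{n,1})$ is connected. If $n=3$ and $\mathcal R=\mathcal E$, this is Lemma 4.2.

In the remaining cases, let $r$ and $s$ be nonadjacent roots of $I_{n,1}$. By Lemma 6.1 there is a vector $t\in I_{n,1}\otimes\mathbb Q$ of norm 1, orthogonal to $r$ and $s$, such that $t\pi^j\in I_{n,1}$ for some $j\ge0$. So it suffices to prove the following claim.

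> If a selfdual lattice $L$ spanning $I_{n,1}\otimes\mathbb Q$ contains $r$, $s$ and $t\pi^j$, then $r$ and $s$ are joined by a path in $X(L)$.

We use induction on $j$. If $j=0$ then $r,t,s$ is such a path. Suppose $j>0$. If $t\pi^{j-1}\in L$ then the inductive hypothesis applies to $L$ itself.

Otherwise $y=t\pi^j$ has norm $p^j$ and does not lie in $L\pi$, so Lemma 6.2 provides lattices $M$ and $L'$. The roots $r$ and $s$ lie in $M$, because they are orthogonal to $y$. The selfdual lattice $L'$ contains them and also $t\pi^{j-1}$, so by induction they are joined by a path in $X(L')$. Since $M$ is large in $L'$, Lemma 5.1 joins them by a path in $X(M)$. As $M\subseteq L$, this is a path in $X(L)$. $\square$

## 7. The reflection groups

In this section we write $W=\operatorname{Reflec}_0L$, which is a normal subgroup of $\operatorname{Aut}L$.

We first treat $n=2$. Over $\mathcal E$ the following lemma is contained in [1, Thm. 6.6]. Over $\mathcal H$, [1, Thm. 6.8] bounds the index of $W$ by 4; see also [15]. Using all eight units of order 6 removes this ambiguity, and gives one proof for both rings.

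**Lemma 7.1.** *Let $L=I_{2,1}$. Then $\operatorname{Aut}L=W\cdot\{\pm I\}$, and if $\mathcal R=\mathcal H$ then $\operatorname{Aut}L=W$.*

*Proof:* We use the coordinates of Section 3, with $\Lambda$ spanned by a root $e$. Let $\xi$ be a unit of order 6, and let $R$ be the $\xi$-reflection in $e$. If $T=T_{x,z}$ preserves $L$, then by (3.1) the group $W$ contains
$$
T^{-1}RTR^{-1}=T_{Rx-x,\,-\operatorname{Im}\langle Rx|x\rangle}.
$$
Take $x=-e\xi u$ with $u$ a unit. Then $Rx-x=eu$, and when $u=1$ the translation displayed is $T_{e,\operatorname{Im}\xi}$. Comparing these for the various $\xi$ shows that $W$ contains $T_{0,z}$ for all $z\in\operatorname{Im}\mathcal R$. Letting $u$ vary then shows that $W$ contains every translation preserving $L$.

An automorphism fixing both $\rho$ and $\sigma$ is trivial or a reflection in $e$. Since the translations are transitive on null vectors of height 1, $W$ contains the whole stabilizer of $\rho$.

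Next, the $\xi$-reflection in the root $\sigma+\rho\xi$ carries $\rho$ to $-\sigma\bar\xi$. This applies to any two null vectors with inner product 1. By Lemma 3.1, $W$ is therefore transitive on primitive null vectors up to unit multiples.

Exchanging the roles of $\rho$ and $\sigma$, we find that $W$ carries $\rho$ to $\rho\bar\xi'\bar\xi$, for any units $\xi,\xi'$ of order 6. The units $u$ with $\rho u\in W\rho$ form a group. Over $\mathcal E$ this group contains $\omega$. Over $\mathcal H$ it is the whole unit group, because the units of order 6 generate that group and it has no subgroup of index 2. So $W\cdot\{\pm I\}$ is transitive on primitive null vectors, and over $\mathcal H$ so is $W$. The lemma follows. $\square$

**Theorem 7.2.** *Let $L=I_{n,1}$ with $n\ge2$. Then $\operatorname{Reflec}_0L$ acts transitively on the roots of $L$, and*

(i) *if $\mathcal R=\mathcal E$ then $\operatorname{Aut}L=\operatorname{Reflec}L=\operatorname{Reflec}_0L\times\{\pm I\}$;*

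(ii) *if $\mathcal R=\mathcal H$ then $\operatorname{Aut}L=\operatorname{Reflec}L=\operatorname{Reflec}_0L$.*

*Proof:* By Thm. 6.3, transitivity will follow if adjacent roots are equivalent under $W$. The reflections in a root carry it to all its unit multiples.

Suppose $\langle r|s\rangle=1$. Let $\xi$ be a unit of order 6, and let $R_r$ and $R_s$ be the $\xi$-reflections in $r$ and $s$. Then
$$
R_sR_r(s)=R_s(s-r\bar\xi)=s(\xi+\bar\xi^2)-r\bar\xi=-r\bar\xi ,
$$
so $r$ and $s$ are equivalent. This is the braiding argument of [1, Lemma 6.5].

Suppose instead that $\langle r|s\rangle=0$. The complement of $r$ and $s$ is $I_{n-2,1}$, so it contains a vector $k$ of norm $-1$. The root $r+s+k$ has inner product 1 with both $r$ and $s$, so they are again equivalent. This proves transitivity.

We now show by induction on $n$ that $\operatorname{Aut}L=W\cdot\{\pm I\}$, and that $\operatorname{Aut}L=W$ over $\mathcal H$. Lemma 7.1 is the case $n=2$. If $n\ge3$ and $r$ is a root, then by transitivity $\operatorname{Aut}L$ is generated by $W$ and the stabilizer of $r$. This stabilizer is the automorphism group of $r^\perp\cong I_{n-1,1}$. The reflections in roots of $r^\perp$ extend to elements of $W$. The negation of $r^\perp$ extends to the product of $-I$ and the $(-1)$-reflection in $r$. This completes the induction and proves (ii).

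For (i) we argue as in [1, Thm. 6.6]. The group $\operatorname{Aut}L$ acts on the quadratic space $L/L\pi$ over $\mathbb F_3$. Its spinor norm is a homomorphism to $\{\pm1\}$ that sends the reflection in a vector $x$ to $x^2$. A reflection in a root acts trivially or as a reflection in a vector of norm 1, so $W$ lies in the kernel.

On the other hand, $-I$ is the product of the $(-1)$-reflections in the standard basis vectors, so it has spinor norm $-1$. Hence $\operatorname{Aut}L=W\times\{\pm I\}$. The $(-1)$-reflection in a vector of norm 2 also has spinor norm $-1$, so together with $W$ it generates $\operatorname{Aut}L$. $\square$

**Corollary 7.3.** *Let $n\ge2$, and let $\Gamma$ be the group of isometries of $\mathbb KH^n$ induced by $\operatorname{Aut}I_{n,1}$.*

(i) *The group $\Gamma$ is a discrete reflection group of finite covolume. It is generated by the conjugates of a single reflection of order 6.*

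(ii) *The topological space $\Gamma\backslash\mathbb KH^n$ is simply connected.*

(iii) *The abelianization of $\operatorname{Aut}I_{n,1}$ is $\mathbb Z/6\times\mathbb Z/2$ over $\mathcal E$ and $\mathbb Z/3$ over $\mathcal H$.*

*Proof:* The group $\Gamma$ is arithmetic, so it is discrete and has finite covolume by Borel and Harish-Chandra [7]. Since $-I$ acts trivially on $\mathbb KH^n$, Thm. 7.2 shows that $\Gamma$ is the image of $W$. By transitivity, $W$ is generated by the $W$-conjugates of the reflections in one root. These reflections, with the identity, form a copy of the unit group $\mathcal R^\times$, which is normally generated by one element of order 6. This proves (i).

By Armstrong's theorem [3], the fundamental group of the quotient is $\Gamma$ modulo the subgroup generated by the elements with fixed points. This proves (ii).

We have just seen that the abelianization of $W$ is a quotient of that of $\mathcal R^\times$, which is $\mathbb Z/6$ or $\mathbb Z/3$. The determinant on $L$, respectively on $L/L\pi$, shows that it is no smaller. So (iii) follows from Thm. 7.2. $\square$

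*Remark:* The lattices $I_{1,1}$ are reflective by [1, §6]. Together with Thms. 2.1 and 7.2, this shows that every selfdual Lorentzian lattice of dimension at least 2 over $\mathcal E$ or $\mathcal H$ is reflective.

## 8. Comparison with the real and Gaussian cases

Since Thm. 7.2 is false over $\mathbb Z$, it is worth identifying a step of the proof that fails there. Our graph has edges between roots $r$ and $r+\rho$ whose mirrors meet only at infinity, and we used a unit of order 6 to show that such roots are equivalent under reflections.

Over $\mathbb Z$ they need not even be equivalent under the full automorphism group. Write $I_{2,1}$ as the span of a root $e$ and null vectors $\sigma,\rho\in e^\perp$ with inner product 1. Then $e^\perp$ is even, while $(e+\rho)^\perp$ contains the vector $\sigma-e$ of norm 1.

The same example works over $\mathcal G$. So our argument does not decide whether the selfdual Gaussian lattices are reflective in high dimensions. It also says nothing about cocompact reflection groups, because Lemmas 4.1 and 5.1 depend on null vectors. Finally, each group in Thm. 7.2 is finitely generated, and hence generated by finitely many reflections, but the proof does not exhibit a small generating set. It would be interesting to find one that plays the part of Vinberg's simple roots.

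## References

[1] D. Allcock. New complex- and quaternion-hyperbolic reflection groups. *Duke Math. J.*, 103:303–333, 2000. Numbering as in arXiv:math/9907193.

[2] D. Allcock. The Leech lattice and complex hyperbolic reflections. *Invent. Math.*, 140:283–301, 2000.

[3] M. A. Armstrong. The fundamental group of the orbit space of a discontinuous group. *Proc. Cambridge Philos. Soc.*, 64:299–301, 1968.

[4] C. Bachoc. Voisinage au sens de Kneser pour les réseaux quaternioniens. *Comment. Math. Helv.*, 70:350–374, 1995.

[5] T. Basak and J. McCammond. Lorentzian lattices from graphs. arXiv:2611.35602, 2026.

[6] M. Belolipetsky. Arithmetic hyperbolic reflection groups. *Bull. Amer. Math. Soc.*, 53:437–475, 2016.

[7] A. Borel and Harish-Chandra. Arithmetic subgroups of algebraic groups. *Ann. of Math.*, 75:485–535, 1962.

[8] P. Deligne and G. D. Mostow. Monodromy of hypergeometric functions and non-lattice integral monodromy. *Publ. Math. IHES*, 63:5–89, 1986.

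[9] P. Engel. A modular interpretation of $\mathrm{PU}(I^{\mathcal E}_{12,1})\backslash\mathbb B^{12}$. In *Report on the first Jane Street Math+AI Workshop*, arXiv:2612.50916.

[10] E. Falbel and J. R. Parker. The geometry of the Eisenstein–Picard modular group. *Duke Math. J.*, 131:249–289, 2006.

[11] W. Feit. Some lattices over $\mathbb Q(\sqrt{-3})$. *J. Algebra*, 52:248–263, 1978.

[12] J. S. Hsia, Y. Kitaoka and M. Kneser. Representations of positive definite quadratic forms. *J. Reine Angew. Math.*, 301:132–141, 1978.

[14] M. Kneser. Klassenzahlen definiter quadratischer Formen. *Arch. Math.*, 8:241–250, 1957.

[15] A. Mark, J. Paupert and D. Polletta. Picard modular groups generated by complex reflections. arXiv:2112.07797, 2021.

[16] G. D. Mostow. Generalized Picard lattices arising from half-integral conditions. *Publ. Math. IHES*, 63:91–106, 1986.

[17] M. N. Prokhorov. Absence of discrete groups of reflections with a noncompact fundamental polyhedron of finite volume in a Lobachevskii space of high dimension. *Izv. Akad. Nauk SSSR Ser. Mat.*, 50:413–424, 1986.

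[18] W. P. Thurston. Shapes of polyhedra and triangulations of the sphere. *Geom. Topol. Monogr.*, 1:511–549, 1998.

[19] E. B. Vinberg. Absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension. *Trudy Moskov. Mat. Obshch.*, 47:68–102, 1984.

[20] B. Xie, J. Wang and Y. Jiang. Generators of the Eisenstein–Picard modular group in three complex dimensions. arXiv:1111.6796, 2011.
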